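\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{mathrsfs}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hbc}{\mathrm{H}_\mathrm{cb}}
\newcommand{\hb}{\mathrm{H}_\mathrm{b}}
\newcommand{\hc}{\mathrm{H}_\mathrm{c}}
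\newcommand{\hh}{\mathrm{H}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\begin{document}

\title[The bounded cohomology of semi-simple Lie groups]{The bounded cohomology of $\SL_2(\RR)$\\ and of all semi-simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The continuous bounded cohomology of a connected semi-simple Lie group with finite centre is identified, in all degrees, with the cohomology of an explicit finite-dimensional complex. In rank one it coincides with the continuous cohomology. In particular it vanishes above degree two for $\SL_2(\RR)$, and the theorem of Bucher and Monod on boundary-transitive groups extends from trees to hyperbolic spaces. We also list all the semi-simple groups whose comparison map is an isomorphism.
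\end{abstract}

\maketitle

\section{Introduction}
For a connected semi-simple Lie group $G$ with finite centre, Monod asked in~\cite[Pr.~A]{MonodICM} whether the comparison map $\hbc^*(G)\to\hc^*(G)$ is an isomorphism. (Coefficients are real and trivial throughout.) The non-Archimedean form of the question is settled. Bucher and Monod~\cite{BM} proved vanishing for groups acting properly on a locally finite tree and transitively on its boundary, and Monod~\cite{MonodFlat} extended this to strongly transitive actions on Euclidean buildings. For Lie groups, Kupers, Rudenko and Sierra recently showed that the comparison map is always onto~\cite{KRS1} but not always injective~\cite{KRS2}. To our knowledge, $\hbc^*(G)$ has not been determined for any non-compact simple Lie group. We determine it for all of them. In rank one, the outcome frees the theorem of~\cite{BM} from trees.

\begin{thm}\label{thm:hyp}
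Let $G$ be a locally compact group with a continuous proper isometric action on a proper geodesic Gromov-hyperbolic space. If the boundary has more than two points and $G$ is transitive on it, then $\hbc^n(G)\to\hc^n(G)$ is an isomorphism for all $n$.
\end{thm}

For trees the target vanishes when $n>0$ and this is~\cite[Thm.~1]{BM}, which we shall quote. The new case is that of rank one Lie groups. It completes the picture for $\SL_2$ over local fields and, through~\cite[Cor.~4]{BM}, gives vanishing over $S$-integers.

\begin{cor}\label{cor:SL}
The space $\hbc^n(\SL_2(\RR))$ vanishes for $n\neq 0,2$, and $\hbc^n(\SL_2(\CC))$ vanishes for $n\neq 0,3$.

If $S$ is a finite set of primes, then $\hb^n(\SL_2(\ZZ[S^{-1}]))=0$ for $2<n<2|S|+2$.\qed
\end{cor}

Earlier results reached degree $4$ for $\SL_2(\RR)$, by~\cite{BuM1,BuM2,HO}. They reached degree~$4$ for the other real hyperbolic spaces and degree~$3$ for the complex ones; see~\cite{BS} and its references.

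\medskip
To state the general result, let $X$ be the symmetric space of $G$ and let $\fa$ be a Cartan subspace of the Lie algebra $\fg$. A subspace $F\subseteq\fg$ is \textbf{singular} if it is conjugate to an intersection of kernels of restricted roots in $\fa$; this includes $\fa$ and $0$. Its \textbf{parallel set} $X_F\subseteq X$ consists of the points at which all elements of $F$ are infinitesimal transvections. It is convex and splits as $F\times Y_F$, where $\exp F$ translates the first factor and $Y_F$ is a point or a symmetric space of non-compact type. Thus $X_0=X$, while $X_\fa$ is a maximal flat.

A \textbf{$k$-flag} is a sequence $\lambda=(F_0\supsetneq\cdots\supsetneq F_k)$ of singular subspaces. Put $Y_\lambda=X_{F_0}/\exp F_k$ and view differential forms on $Y_\lambda$ as forms on $X_{F_0}$. Let $\sE^{k,q}$ be the space of $G$-equivariant families $(\omega_\lambda)$, where $\lambda$ is a $k$-flag and $\omega_\lambda$ is a $q$-form on $Y_\lambda$. There are finitely many orbits of flags and the stabiliser $G_\lambda$ contains the transvections of $X_{F_0}$. Hence the $\omega_\lambda$ are parallel and $\sE$ is finite-dimensional. If $\del_i$ deletes $F_i$, we have a differential
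$$(\delta'\omega)_\lambda=\sum_i(-1)^i\,\omega_{\del_i\lambda}\big|_{X_{F_0}}.$$

\begin{thm}\label{thm:main}
For every connected semi-simple Lie group $G$ with finite centre and every $n$,
$$\hbc^n(G)\ \cong\ \bigoplus_{k+q=n}\hh^k(\sE^{*,q},\delta').$$
The comparison map corresponds to evaluation at the flag $(0)$, with values in $\Omega^n(X)^G\cong\hc^n(G)$.
\end{thm}

\begin{cor}\label{cor:finite}
For these groups, $\hbc^n(G)$ is finite-dimensional and Hausdorff for all $n$, and vanishes for $n>\dim X$. The comparison map is an isomorphism for $n\leq 4$.
\end{cor}

In this generality, injectivity was known for $n\leq 2$ by~\cite{BuM1}; for particular families in degrees $3$ and $4$, see~\cite{BS,GCQ}. The bound $4$ is optimal, since the counterexample of~\cite{KRS2} lies in $\hbc^5(\SL_3(\CC))$. (That paper reports that Z.~Zhou also found a counterexample.) We shall see that this class spans the entire kernel for $\SL_3(\CC)$. More generally, we can answer Monod's question for each group.

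\begin{cor}\label{cor:list}
The comparison map of a connected semi-simple Lie group with finite centre is an isomorphism in all degrees if and only if each simple ideal of $\fg$ has real rank at most one or is one of
$$\fsl_3(\RR),\quad \fso(2,2\ell+1)\ \ (\ell\geq 1),\quad \fsp_4(\CC),\quad \fg_{2(2)},\quad \fg_2(\CC),\quad \mathfrak f_{4(4)}.$$
\end{cor}

Our starting point is the idea of~\cite{BM} to subdivide simplices into aligned ones and then to use the amenability of a line stabiliser. In a symmetric space we replace lines by \emph{slabs}, and we bound the norm of fillings by bounding their support, as in~\cite{MonodFlat}. The subdivision is now only approximate. However, its error decays exponentially with the radius of the slabs, whereas solving a coboundary equation on slabs has a polynomial cost. This allows us to halve the norm of a cocycle, and iteration produces a bounded primitive. The surjectivity theorem of~\cite{KRS1} is not used, and receives another proof along the way.

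\section{The complex of slab chains}
In this section and the next, $G$ is as in Theorem~\ref{thm:main}. We give $X=G/K$ the base point $o$ and the metric defined by the Killing form $\langle\cdot,\cdot\rangle$. Each $z\in X$ determines a Cartan involution $\theta_z$, its $(-1)$-eigenspace $\fp_z\cong T_zX$, and a norm $|U|_z^2=-\langle U,\theta_zU\rangle$ on $\fg$. The index is omitted when $z=o$, and $\fa\subseteq\fp$. We have $|\beta(H)|\leq|H|$ for all roots $\beta$ and all $H\in\fa$, and
\begin{equation}\label{eq:basic}
|U|_{z'}\leq e^{d(z,z')}|U|_z,\qquad d(\exp(U)z,z)\leq|U|_z.
\end{equation}
Every subset of a singular subspace lies in a smallest one, its \textbf{hull}. The hull consists of the $\RR$-diagonalisable elements in the centre of the centraliser of that subset. The letter $C$ denotes various constants which depend only on $G$, on the degree and on the integer called $m$, if any.

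For $r\geq1$, an \textbf{$r$-slab} is a convex set $F\times B\subseteq X_F$, where $F$ is singular and $B\subseteq Y_F$ is a closed ball of radius $r$. In rank one, slabs are just balls and geodesic lines. Let $\sS(r)$ be the set of ordered tuples contained in some $r$-slab, and $\sS(r,\eps)$ the set of those contained in the open $\eps$-neighbourhood of some $r$-slab. Both are $G$-invariant and stable under passing to faces. The former is $\sigma$-compact and the latter is open. Chains are integral combinations of tuples, with the $\ell^1$-norm, and for tuples we write $d(x,x')=\max_i d(x_i,x'_i)$.

Let $\sB^q$ be the Banach space of bounded $G$-invariant Borel functions on $X^{q+1}$, with the sup-norm and the usual coboundary $\delta$. We do not identify functions that agree almost everywhere.

\begin{thm}\label{thm:psi}
Given $n$ and $R\geq1$, there are linear maps $\Psi\colon\sB^q\to\sB^q$ for $q\leq n$ which commute with $\delta$ and have the following properties, with $C$ independent of $R$.
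\begin{enumerate}[label=(\roman*)]
\item $\|\Psi c\|\leq C\sup\{|c(x)|:x\in\sS(CR,Ce^{-R})\}$.
\item $\Psi c=c$ on $\sS(R)$.
\item If $c$ is a cocycle, then $c-\Psi c=\delta b$ with $\|b\|\leq C\|c\|$.
\end{enumerate}
\end{thm}

Fix a unit vector $H_0$ in the open positive chamber of $\fa$ and let $\xi_0$ be the endpoint of the ray $\exp(tH_0)o$. Given $\xi\in G\xi_0$, let $\phi_t\colon X\to X$ move each point by the distance $t\geq0$ towards $\xi$. This map is $1$-Lipschitz.

\begin{lem}\label{lem:cover}
For every $\xi\in G\xi_0$ and every $r$-slab $Z$, the set $\bigcup_{t\geq0}\phi_t(Z)$ is covered by the $e^{-r}$-neighbourhoods of at most $C$ slabs of radius $Cr$.
\end{lem}

\begin{proof}
After a translation, $Z=\exp(F)B$, where $F\subseteq\fa$ and $B$ is the ball of radius $r$ around $o$ in $X_F$.

Suppose first that $\xi\in\del X_F$. Using $K$ we can arrange $\xi=\xi_0$; then $F$ commutes with $H_0$ and so still lies in $\fa$. The map $\phi_t$ preserves $X_F$ and commutes with $\exp F$. In Iwasawa coordinates, a point of $B$ is $b=a\exp(U)o$ with $|U|\leq e^{Cr}$, and $\phi_t(b)=a\exp(U)\exp(tH_0)o$. Therefore
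\begin{equation}\label{eq:contract}
d(\phi_t(b),X_\fa)\leq|e^{-t\ad H_0}U|\leq e^{-t/C}|U|.
\end{equation}
Thus there is $t_0\leq Cr$ such that $\phi_t(Z)$ is within $e^{-r}/3$ of the slab $X_\fa$ for $t\geq t_0$. For $t\leq t_0$ it stays in a fixed $(r+t_0)$-slab.

Since $\phi_t$ is $1$-Lipschitz, it remains to cover an arbitrary $Z$, up to an error $e^{-r}/3$, by at most $C$ slabs of radius $Cr$ whose parallel sets contain $\xi$ at infinity. For $w$ in the Weyl group $W$, let $\mathfrak n_w$ be the sum of the root spaces $\fg_\beta$ with $\beta(wH_0)<0$. By the Bruhat decomposition, the maps $U\mapsto\exp(U)w\xi_0$ are open embeddings of the $\mathfrak n_w$ whose images cover the compact space $G\xi_0$. Hence there is $C_0$ such that for each $H\in F$ we can write
$$\exp(-H)\xi=\exp(U(H))\,w\xi_0,\qquad w=w(H),\quad U(H)\in\mathfrak n_w,\quad|U(H)|\leq C_0.$$
The element $U^w=e^{\ad H}U(H)$ is the coordinate of $\xi$ in the chart $w$, so it depends only on $w$. The root components of $U(H)$ are $e^{-\beta(H)}U^w_\beta$. For a threshold $T\geq1$, put
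$$\Sigma(H)=\big\{\beta: e^{-\beta(H)}|U^w_\beta|\geq e^{-T}\big\}.$$
The pair $(w(H),\Sigma(H))$ takes at most $C$ values. Let $Q\subseteq F$ be the set where it equals a given $(w,\Sigma)$, and let $F'=F\cap\bigcap_{\beta\in\Sigma}\ker\beta$. Each $\beta\in\Sigma$ varies by at most $T+\log C_0$ on $Q$. Thus $Q$ has diameter at most $CT$ modulo $F'$, and $\exp(Q)B$ lies in an $(r+CT)$-slab $Z'\subseteq X_{F'}$.

The element $U'=\sum_{\beta\in\Sigma}U^w_\beta$ centralises $F'$, whence $\exp(U')w\xi_0\in\del X_{F'}$. Setting $g=\exp(U^w)\exp(-U')$, we find $\xi\in\del(gX_{F'})$. For $H\in Q$ we have
$$\exp(-H)\,g\exp(H)=\exp(U(H))\exp(-e^{-\ad H}U'),$$
where $U(H)$ and $e^{-\ad H}U'$ have norm at most $C_0$ and differ by at most $Ce^{-T}$. This product is therefore $Ce^{-T}$-close to the identity. By~\eqref{eq:basic}, $g$ moves each point of $\exp(Q)B$ by at most $Ce^{r-T}$. If $T$ is a large enough multiple of $r$, then $\exp(Q)B$ is within $e^{-r}/3$ of $gZ'$, as required.
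\end{proof}

The next lemma is a form of Monod's support control~\cite[\S2]{MonodFlat}.

\begin{lem}\label{lem:fill}
Let $\eps\geq e^{-r}$. Every reduced $q$-cycle $z$ on $\sS(r,\eps)$ of norm at most $m$ bounds a chain on $\sS(Cr,2\eps)$ of norm at most $C$.
\end{lem}

\begin{proof}
Realise $z$ by geodesic simplices. We obtain a singular cycle contained in the $\eps$-neighbourhoods of at most $m$ slabs, because these neighbourhoods are convex. Add to this list the slabs provided by Lemma~\ref{lem:cover} for $\xi_0$, as well as $X_\fa$. Let $V_1,\dots,V_p$ be the open $2\eps$-neighbourhoods of all these slabs; here $p\leq C$. The homotopy $\phi_t$ keeps the cycle in $\bigcup V_j$, and by~\eqref{eq:contract} it eventually brings it into the convex neighbourhood of $X_\fa$. So the cycle bounds in $\bigcup V_j$. By the theorem on small simplices, it bounds a singular chain each of whose simplices lies in some $V_j$. Passing to vertices, $z$ bounds a chain of tuples each of which lies in some $V_j$.

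Call two points equivalent if they belong to the same sets $V_j$. In our filling, replace every point that is not a vertex of $z$ by a fixed representative of its class. This shows that $z$ bounds in a subcomplex of $\sS(Cr,2\eps)$ with at most $m(q+1)+2^p$ vertices. Up to isomorphism, there are finitely many such complexes of dimension $q+1$ and finitely many cycles of norm at most $m$ in each. The bound on the norm follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psi}]
We construct by induction on $q$ a $G$-equivariant chain map $\psi$ which sends $\bar g=(g_0,\dots,g_q)\in G^{q+1}$ to a chain on $\sS(CR,2^qe^{-R})$ of norm at most $C$. Fix a countable dense set $\Delta\subseteq X$ containing $o$. All vertices of $\psi(\bar g)$ will lie in $\bigcup_i g_i\Delta$.

If $\bar go\in\sS(R)$, put $\psi(\bar g)=\bar go$. This is compatible with faces and covers the case $q=0$. Otherwise Lemma~\ref{lem:fill} fills the cycle $\psi(\del\bar g)$, and by openness the new vertices can be moved into $g_0\Delta$. Enumerate the chains of norm at most $C$ on the countable set $\{0,\dots,q\}\times\Delta$ and map them to $X$ by $(i,y)\mapsto g_iy$. Let $\psi(\bar g)$ be the first one that has boundary $\psi(\del\bar g)$ and the required support. These conditions on $\bar g$ are Borel and invariant, so $\psi$ is Borel and equivariant. Now define
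$$\Psi c(g_0o,\dots,g_qo)=\int_{K^{q+1}}c\big(\psi(g_0k_0,\dots,g_qk_q)\big)\,\dd k.$$
Properties (i) and (ii) are clear. For (iii), define $h(\bar g)$ inductively as the cone with apex $g_0o$ over the cycle $\bar go-\psi(\bar g)-h(\del\bar g)$. This is an equivariant Borel homotopy of norm at most $C$, and we average it over $K^{q+1}$ in the same way.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
Two standard devices will each be used more than once.

\smallskip\noindent
\emph{Perturbation.} Let $D=D_1+D_2$ be a differential and suppose $D_1h+hD_1=1$. If $N=D_2h+hD_2$ is nilpotent in each degree, then $h(1+N)^{-1}$ is a contracting homotopy for $D$. Indeed, $1+N=Dh+hD$ commutes with $D$.

\smallskip\noindent
\emph{Averaging.} Suppose that a mean $\nu_z$ is attached equivariantly to each point $z$ of a space. Then $Af(x)=f(\nu_{x_0},\dots,\nu_{x_q})$ defines a cochain map, where the means are applied starting from the last variable. It is homotopic to the identity by
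$$\sum_i(-1)^if(x_0,\dots,x_i,\nu_{x_i},\dots,\nu_{x_{q-1}}).$$
On a symmetric space we can take for $\nu_z$ a smooth radial probability density supported in the unit ball around $z$; we then speak of \textbf{smoothing}. It makes bounded Borel cochains Lipschitz, and its homotopy preserves both continuity and the Lipschitz property. The continuous elements of $\sB^*$ compute $\hbc^*(G)$ by~\cite[7.4.10]{Monod}, and hence so does $\sB^*$.

\medskip
A \textbf{framed tuple} is a pair $(\lambda;x)$ where $\lambda$ is a $k$-flag and $x\in X_{F_0}^{q+1}$. Its \textbf{width} $w$ is the diameter of the image of $x$ in $Y_\lambda$. The width does not increase if we delete a point or a subspace. For invariant functions $f$ on framed tuples, Borel in $x$, set
$$\|f\|_m=\sup\frac{|f(\lambda;x)|}{(1+w)^m},\qquad
\|f\|'_m=\|f\|_m+\sup_{0<d(x,x')\leq1}\frac{|f(\lambda;x)-f(\lambda;x')|}{(1+w)^m\,d(x,x')}.$$
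Let $\sP^{k,q}$, respectively $\sL^{k,q}$, be the space on which some $\|f\|_m$, respectively some $\|f\|'_m$, is finite. We grade $\sP$, $\sL$ and $\sE$ by $k+q$, and give $\sP$ and $\sL$ the differential $D=\delta'+(-1)^k\delta$. A linear map is \textbf{tame} if, in each degree and for each $m$, it is bounded from the norm of index $m$ to some norm of the target.

There are cochain maps
$$\sB\xrightarrow{\ \pi\ }\sP\xleftarrow{\ I\ }\sE.$$
Here $\pi c(\lambda;x)$ equals $c(x)$ if $k=0$ and vanishes otherwise, while $I\omega(\lambda;x)$ is the integral of $\omega_\lambda$ over the geodesic simplex spanned by $x$. The first proposition below is a quantitative van Est theorem; compare~\cite{Dupont}, and~\cite{PP} for polynomial bounds. The second says that nothing is lost by framing the tuples of $\sS(r)$.

\begin{prop}\label{prop:vanest}
The map $I$ takes values in $\sL$. Both $I\colon\sE\to\sL$ and $I\colon\sE\to\sP$ are homotopy equivalences, with tame inverses and tame homotopies.
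\end{prop}

\begin{prop}\label{prop:frame}
For $r\geq1$ there is a cochain map $\Theta$ from $\sP$ to the invariant functions on $\sS(r)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Theta\pi c$ is the restriction of $c$, for all $c\in\sB$.
\item If $f\in\sP^n$ is a cocycle, there is $u\in\sP^{n-1}$ with $\|u\|_0\leq Cr^m\|f\|_m$ such that $f=\pi\Theta f+Du$ on framed tuples of width at most $r$.
\item If $f\in\sL^n$, then $\Theta f$ extends to some $\widetilde f\in\sB^n$ whose norm and $\frac12$-H\"older constant are at most $Cr^m\|f\|'_m$.
\end{enumerate}
\end{prop}

Let us deduce that $\pi$ induces an isomorphism onto $\hh^n(\sP)\cong\hh^n(\sE)$. Given $R\geq1$, we apply Theorem~\ref{thm:psi} up to degree $n+1$, and Proposition~\ref{prop:frame} with the radius $r=CR$ of Theorem~\ref{thm:psi}(i).

\smallskip\noindent
\emph{Injectivity.} The case $n=0$ being trivial, we prove for $n\geq 1$:
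\begin{equation}\label{eq:ubc}
\text{if $c\in\sB^n$ is a cocycle and $\pi c$ is exact, then $c=\delta b$ with $\|b\|\leq C\|c\|$.}
\end{equation}
Let $c'$ be the smoothing of $c$, so that $\|\pi c'\|'_0\leq C\|c\|$. Since $\sE$ is finite-dimensional, Proposition~\ref{prop:vanest} gives $\pi c'=Df$ with $\|f\|'_m\leq C\|c\|$, for some $m$ depending only on $G$ and $n$. The cocycle $c'-\delta\widetilde f$ vanishes on $\sS(r)$ by Proposition~\ref{prop:frame}(i). Its norm and H\"older constant are at most $CR^m\|c\|$. Consequently $c_1=\Psi(c'-\delta\widetilde f)$ satisfies
$$\|c_1\|\leq CR^me^{-R/2}\|c\|.$$
Fix $R$, independently of $c$, so that $\|c_1\|\leq\frac12\|c\|$. The smoothing homotopy and Theorem~\ref{thm:psi}(iii) give $c-c_1=\delta b_1$ with $\|b_1\|\leq C\|c\|$. In particular $\pi c_1$ is exact and we can repeat the argument. The resulting series $\sum b_i$ converges geometrically in $\sB^{n-1}$, which proves~\eqref{eq:ubc}.

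\smallskip\noindent
\emph{Surjectivity.} Let $f=I\omega$ for a cocycle $\omega\in\sE^n$, normalised so that $\|f\|'_m\leq1$ for some $m$. We now let $R$ vary. Since $\delta\widetilde f$ vanishes on $\sS(r)$, we have $\|\delta\Psi\widetilde f\|\leq CR^me^{-R/2}$. By~\eqref{eq:ubc} in degree $n+1$, there is $b_R$ with $\|b_R\|\leq CR^me^{-R/2}$ such that $c_R=\Psi\widetilde f-b_R$ is a cocycle. With $u$ as in Proposition~\ref{prop:frame}(ii), consider the cocycle
$$v=\pi c_R-f+Du.$$
Where $w\leq R$, it equals $-\pi b_R$ by Theorem~\ref{thm:psi}(ii). Where $w>R$, it is bounded by $C(1+w)^m$. Thus $\|v\|_{m+1}\leq C/R$. As $I$ has a tame inverse, the class of $\pi c_R$ converges to that of $f$ in the finite-dimensional space $\hh^n(\sE)$. The image of $\hbc^n(G)$ is a linear subspace, hence closed, so it contains the class of $f$.

\smallskip
Finally, let $c$ be a Lipschitz cocycle and write $\pi c=I\omega+Df$ with $f\in\sL$. Evaluating at the flag $(0)$ shows that $c$ corresponds to $\omega_{(0)}$ under van Est's isomorphism. This establishes Theorem~\ref{thm:main}, subject to the two propositions.

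\begin{proof}[Proof of Proposition~\ref{prop:vanest}]
The geodesic simplex of $x$ projects to a geodesic simplex in $Y_\lambda$. By convexity of the metric, the latter is $Cw$-Lipschitz and moves by at most $d(x,x')$ when $x$ is replaced by $x'$. This bounds $I\omega$ and, by Stokes's formula, its variation. So $I\omega\in\sL$.

We need tame contractions of the mapping cones of $I$. By perturbation with $D_2=\pm\delta'$, it is enough to treat one flag $\lambda$ at a time, with the differential $\delta$ and the group $G_\lambda$. Write $V=X_{F_0}=F_k\times Y$ with $Y=Y_\lambda$. Let $\sL(V)\subseteq\sP(V)$ and $\sL(Y)\subseteq\sP(Y)$ be the corresponding complexes of $G_\lambda$-invariant functions. By smoothing, both inclusions are tame homotopy equivalences.

The group $G_\lambda$ acts on the vector space $F_k$ through a finite group. Choose a mean on $F_k$ invariant under this group and under translations. It defines an equivariant family of means on the fibres of $V\to Y$. Translating the variables along $F_k$ changes neither the width nor the Lipschitz bounds. Thus averaging shows that the pull-back $\sL(Y)\to\sL(V)$ is a tame homotopy equivalence.

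It remains to consider $I\colon\Omega^*(Y)^{G_\lambda}\to\sP(Y)$. To $f\in\sP^q(Y)$ we associate the Whitney form
$$\omega_f=\int_{Y^{q+1}}f(y_0,\dots,y_q)\ \nu(y_0)\,\dd\nu(y_1)\wedge\cdots\wedge\dd\nu(y_q)$$
on the convex set of compactly supported probability measures $\nu$ on $Y$. Since $\nu$ has mass $1$ and $\dd\nu$ has mass $0$, we have $\dd\omega_f=\omega_{\delta f}$. Pulling $\omega_f$ back by the smoothing kernel $y\mapsto\nu_y$ defines a tame cochain map $J\colon\sP(Y)\to\Omega^*(Y)^{G_\lambda}$.

A tuple $y$ determines two simplices of measures, both compatible with faces. One is the image of its geodesic simplex under the kernel, and the other is the affine simplex on the Dirac masses at the $y_i$. The affine homotopy between them is $C(1+w)$-Lipschitz in total variation, and is supported within distance $1$ of the convex hull of $y$. Integrating $\omega_f$ over it gives a tame homotopy from $IJ$ to the operator of integration over the affine simplex. That operator is the identity in degree zero and is a universal linear combination of values $f(y_{i_0},\dots,y_{i_q})$. Coning from $y_0$, as in the proof of Theorem~\ref{thm:psi}, makes it tamely homotopic to the identity.

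It follows that $I(JI\omega-\omega)$ is exact in $\sP(Y)$, and thus has a continuous primitive. Since $I$ realises van Est's isomorphism~\cite{Dupont}, we conclude $JI\omega=\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frame}]
Let $(\varpi_\alpha)$ be the basis of $\fa$ dual to the simple roots. Given $a,b\in X$, write $a=go$ and $b=g\exp(\mu)o$, with $\mu=\mu(a,b)$ in the closed positive chamber. Recall that $\mu$ is a Lipschitz function of $(a,b)$. If $\alpha(\mu)>0$, then
$$H_\alpha(a,b)=\Ad(g)\varpi_\alpha$$
does not depend on the choice of $g$. The vector $v=\sum_\alpha\alpha(\mu)H_\alpha(a,b)\in\fp_a$ satisfies $b=\exp(v)a$.

Fix $\rho\in[2r,2r+1]$. For $x\in\sS(r)$, call $(\alpha,i,j)$ and $H_\alpha(x_i,x_j)$ \textbf{active} if $\alpha(\mu(x_i,x_j))>\rho$. If $x$ lies in an $r$-slab of $X_F$, then \emph{all active elements belong to $F$}. Indeed, the vector $v$ of $(x_i,x_j)$ commutes with $F$, so we may conjugate until $F\subseteq\fa$ and $v=\mu$. A root $\beta$ vanishing on $F$ satisfies $|\beta(\mu)|\leq2r<\alpha(\mu)$, which forces $\beta(\varpi_\alpha)=0$.

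Let $F(x)$ be the hull of the active elements. Then $x$ lies in $X_{F(x)}$, and its image in $Y_{F(x)}$ has diameter at most $Cr$ by the formula for $v$. Moreover $F(x)$ can only decrease when we pass to a face.

\smallskip
Let $\sM$ be the chain complex spanned by the framed tuples $(\lambda;x)$ with $x\in\sS(r)$ and $F_k\supseteq F(x)$. All of them have width at most $Cr$, and all framed tuples of width at most $r$ occur. Augment $\sM$ by allowing the empty flag, with $k=-1$. The boundary is $\del'+(-1)^k\del$, where $\del'$ deletes subspaces and $\del$ deletes points. Define
$$h(\lambda;x)=(-1)^{k+1}(\lambda,F(x);x),$$
understood to be zero if $F_k=F(x)$. Then $\del'h+h\del'=1$. Perturbation gives an equivariant contraction $\eta$ of the augmented complex, of norm at most $C$, which raises $k$ by at least one.

Put $\vartheta(x)=\eta(\varnothing;x)$ and let $\pi_*$ be the map dual to $\pi$. The contraction identity says that $\vartheta$ is a chain map to $\sM$, that $\pi_*\vartheta=1$, and that $\eta$ is a homotopy on $\sM$ between $\vartheta\pi_*$ and the identity. We define
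$$\Theta f(x)=\int_{2r}^{2r+1}f(\vartheta(x))\,\dd\rho,$$
the integrand being piecewise constant in $\rho$. Then (i) holds. For (ii), let $u$ be the integral of $f\circ\eta$ on framed tuples of width at most $r$, and zero elsewhere. It is Borel in $x$ because a given $F_k$ contains only finitely many singular subspaces.

\smallskip
We turn to (iii), assuming $\|f\|'_m\leq1$. Clearly $|\Theta f|\leq Cr^m$. It suffices to prove
\begin{equation}\label{eq:holder}
|\Theta f(x)-\Theta f(x')|\leq Cr^m\sqrt\eps\qquad\text{for $x,x'\in\sS(r)$ and $\eps=d(x,x')$,}
\end{equation}
since we can then truncate the invariant extension $\inf_{y\in\sS(r)}\big(\Theta f(y)+Cr^m\sqrt{d(\cdot,y)}\big)$. We may assume that $\eps$ is smaller than a constant depending only on $G$ and $n$. Outside a set of $\rho$ of measure $C\eps$, the tuples $x$ and $x'$ have the same active triples. For such $\rho$ we claim:

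\smallskip
\emph{There is $g\in G$ with $d(gx',x)\leq C\sqrt\eps$ which sends each active element of $x'$ to the corresponding active element of $x$.}

\smallskip
Granting this, corresponding faces of $x$ and $gx'$ have the same subspace $F(\cdot)$. Hence $\vartheta(x)$ and $\vartheta(gx')$ involve the same flags with the same coefficients, and~\eqref{eq:holder} follows from the Lipschitz bound on $f$.

To prove the claim, let $H=H_\alpha(a,b)$ and $H'=H_\alpha(a',b')$ be corresponding active elements, and let $v,v'$ be the vectors of the two pairs. We first compare $H$ and $H'$ at $a$. Let $\ell$ be the concave Busemann function of the endpoint of $\exp(tH')a'$, scaled so that its gradient along $[a',b']$ is $H'$. Its gradient $H''$ at $a$ is the image of $H'$ under the element sending $a'$ to $a$ in an Iwasawa subgroup that fixes this endpoint. So $|H''-H'|_a\leq C\eps$, and $H''$ is conjugate to $H$ under the stabiliser of $a$. Concavity and the Lipschitz property of $\mu$ give
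$$\langle H'',v\rangle\geq\ell(b)-\ell(a)\geq\langle H',v'\rangle-C\eps\geq\langle H,v\rangle-C\eps.$$
Since $\rho\geq1$, the vectors $v-H$ and $H$ lie in a common closed chamber. Therefore $\langle H'',v-H\rangle\leq\langle H,v-H\rangle$, and
$$\tfrac12|H-H''|_a^2=\langle H-H'',H\rangle\leq\langle H-H'',v\rangle\leq C\eps.$$
Thus $U=H-H'$ satisfies $|U|_a^2\leq C\eps$.

Next let $z=x_l$ be any vertex. We have $H\in\fp_{x_l}$ and $H'\in\fp_{x'_l}$, whence $|U+\theta_zU|_z\leq C\eps$. As the Killing form does not depend on the base point,
$$|U|_z^2=\langle U,U\rangle+\tfrac12|U+\theta_zU|_z^2\leq|U|_a^2+C\eps^2\leq C\eps.$$
In other words, $H$ and $H'$ are $C\sqrt\eps$-close for the norm $|\cdot|_x=\max_l|\cdot|_{x_l}$, however far apart the vertices are.

List the active elements of $x$ as $H_1,\dots,H_s$. The operators $\ad H_j$ commute and are diagonalisable, with integer eigenvalues in $(-M/2,M/2)$ for some integer $M$ depending only on $G$. Put $\widehat H=\sum M^jH_j$ and define $\widehat H'$ likewise. Then $\ad H_j$ is obtained from $\ad\widehat H$ by taking the $j$-th balanced digit of each eigenvalue. So it is enough to conjugate $\widehat H'$ to $\widehat H$. Consider the map
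$$\operatorname{im}(\ad\widehat H)\times\ker(\ad\widehat H)\longrightarrow\fg,\qquad(U_1,U_2)\longmapsto e^{\ad U_1}(\widehat H+U_2).$$
The operator $\ad\widehat H$ has integer eigenvalues and is self-adjoint for every $|\cdot|_{x_l}$. Hence, for $|\cdot|_x$, the derivative of this map at the origin has an inverse of norm at most $2$. Its second derivative is bounded by $C$ on the unit ball, because the Lie bracket has norm at most $C$. The inverse function theorem thus applies with constants independent of $x$. It gives $\widehat H'=e^{\ad U_1}(\widehat H+U_2)$ with $|U_1|_x,|U_2|_x\leq C\sqrt\eps$.

Now $\ad\widehat H$ and $\ad(\widehat H+U_2)$ commute and are diagonalisable with integer eigenvalues. The same is then true of $\ad U_2$, which is small; so $U_2=0$. By~\eqref{eq:basic}, the element $g=\exp(-U_1)$ proves the claim.
\end{proof}

\subsection*{Scholium: the kernel of the comparison map}
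Since $Y_\lambda=Y_{F_0}\times(F_0/F_k)$, we can write $\sE=\bigoplus\sE_{i,j}$, where $i$ is the degree of a form along $Y_{F_0}$ and $j$ its degree along $F_0/F_k$. We identify $F_0/F_k$ with the orthogonal complement $F_0\ominus F_k$.

\begin{prop}\label{prop:kernel}
Each $\sE_{i,j}$ is a subcomplex. The comparison map is onto and its kernel is isomorphic to the cohomology of $\sE^+=\bigoplus_{i\geq2,\,j\geq1}\sE_{i,j}$.
\end{prop}

\begin{proof}
We first show that an invariant form $\omega$ on $X$ restricts on $X_F$ to a form pulled back from $Y_F$. (For $F=\fa$, see~\cite{Wienhard}.) View $\fg$ as an algebra of Killing fields. Cartan's formulas give $\iota_{[U,U']}\omega=\pm\dd\,\iota_U\iota_{U'}\omega$. If $(e_l)$ and $(e^l)$ are dual bases for the Killing form, any $H\in F$ equals $\sum_l[e_l,[e^l,H]]$. Thus $\iota_H\omega=\pm\dd\zeta$ with $\zeta=\sum_l\iota_{e_l}\iota_{[e^l,H]}\omega$. The form $\zeta$ is invariant under the centraliser of $H$, so its restriction to $X_F$ is parallel. Hence $\iota_H\omega$ vanishes on $X_F$.

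Applied to the parallel set $Y_{F_0}\times(F_0\ominus F_1)$ of $Y_{F_1}$, this shows that $\delta'$ preserves $(i,j)$. Further, $\sE_{1,j}=0$ since $Y_F$ carries no invariant $1$-form.

If $j=0$, the condition on $\omega_\lambda$ involves only $F_0$. Appending the subspace $0$ to flags is then a homotopy, which shows that evaluation at $(0)$ identifies the cohomology of $\sE_{i,0}$ with $\Omega^i(X)^G$.

If $i=0<j$, an element of $\sE_{0,j}$ amounts to a $W$-equivariant family of forms $\omega_\lambda\in\bigwedge^j(F_0\ominus F_k)^*$, indexed by the flags in $\fa$. It is equivalent to require only $\omega_\lambda\in\bigwedge^j(\fa\ominus F_k)^*$. Indeed, the reflection in a root $\beta$ vanishing on $F_0$ fixes $\lambda$, and this forces $\iota_{\beta^\vee}\omega_\lambda=0$. The condition now involves only $F_k$, and $\omega_{(\fa)}=0$. So inserting $\fa$ at the beginning of flags contracts $\sE_{0,j}$.
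\end{proof}

Note that $\sE^+$ vanishes on flags with $k=0$, and on those with $F_0=\fa$. In rank one it is therefore zero. In rank two only the flags $(F\supsetneq0)$ with $\dim F=1$ remain, and the kernel in degree $n\geq4$ is
\begin{equation}\label{eq:ranktwo}
\bigoplus_F\big(\Omega^{n-2}(Y_F)\otimes F^*\big)^{G_F},
\end{equation}
where $F$ ranges over the conjugacy classes of singular lines. For $\SL_3(\CC)$ there is one such class, $G_F$ is connected and $Y_F$ is hyperbolic $3$-space. The kernel is thus one-dimensional and lies in degree~$5$.

\section{Remaining proofs}
\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
We may assume $G$ non-compact. As it preserves no point or pair in the boundary, it contains a hyperbolic isometry; let $\xi$ be its attracting point. A ray to $\xi$ stays near an orbit of $G$. Since $G$ is $\sigma$-compact, Baire's theorem shows that the boundary is $Q\xi$ for some compact $Q\subseteq G$. Hence all rays from a base point, and so all geodesic lines, lie in a bounded neighbourhood of that orbit. It follows that $G$ is a non-elementary hyperbolic group, transitive on its own boundary.

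By~\cite[Thm.~D and \S8]{CCMT}, the quotient of such a group by a compact normal subgroup is of one of two kinds. Either it is a closed group of automorphisms of a locally finite tree, $2$-transitive on the boundary, or it is an open subgroup of the isometry group of a rank one symmetric space. Neither cohomology sees the compact kernel. In the first case both vanish in positive degrees, by~\cite[Thm.~1]{BM} and because the quotient graph is contractible. In the second case, Proposition~\ref{prop:kernel} applies to the identity component, and we take invariants under the finite group of components.
\end{proof}

For a root $\beta$, we denote by $n_\beta\in K$ the usual lift of its reflection in a subgroup of type $\SL_2(\RR)$ attached to $\beta$. Recall that $n_\beta^2$ fixes $\fa$ and acts on $\fg_\gamma$ by $(-1)^{\gamma(\beta^\vee)}$.

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
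Finite-dimensionality is contained in Theorem~\ref{thm:main}, and coboundaries form a closed subspace by~\eqref{eq:ubc}. At least $\dim F_0$ positive roots are non-zero on $F_0$. So if $\omega_\lambda\neq0$, then $k+q\leq\dim F_0+\dim X_{F_0}\leq\dim X$.

The complex $\sE^+$ starts in total degree $4$, with $(k,i,j)=(1,2,1)$. We show that every cocycle $\omega$ of this type is zero. Suppose first that $F_0=\ker\gamma$ is a hyperplane of $\fa$. Every tangent vector of $Y_{F_0}$ can be rotated into $\fa$. It therefore suffices to show, for each root $\gamma$ with this kernel, that
$$\omega_{(F_0,F_1)}(H,\gamma^\vee,U)=0\qquad\text{for } H\in F_0\ominus F_1,\ \ U\in\fp\cap(\fg_\gamma+\fg_{-\gamma}).$$
If some $\gamma(\beta^\vee)$ is odd, this follows from invariance under $n_\beta^2$. Otherwise, in the system of roots vanishing on $F_1$, the root $\gamma$ is a longest root of a component of type $C_\ell$ or $BC_\ell$ with $\ell\geq1$. The roots $\beta\perp\gamma$ of that system are then strongly orthogonal to $\gamma$, and their coroots span $F_0\ominus F_1$. Each such $n_\beta$ fixes the flag, $\gamma^\vee$ and $U$, and reverses $\beta^\vee$. This gives the vanishing.

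For a general flag $(F_0,F_1)$, the cocycle identity now shows that $\omega_{(F_0,F_1)}$ vanishes on $X_F$ for each singular hyperplane $F\supsetneq F_0$ of $\fa$. Hence $\omega_{(F_0,F_1)}(H,H',\cdot)=0$ for $H\in F_0$ and $H'\in\fa$. Rotating into $\fa$ once more, we obtain $\omega=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
We may take $G$ to be a product of simple groups. Injectivity passes to the factors, which are retracts. Conversely, suppose it holds for the factors. Their bounded cohomology is Hausdorff, so the Hochschild--Serre spectral sequence~\cite[12.2.2]{Monod} gives $\dim\hbc^n(G)\leq\dim\hc^n(G)$, and surjectivity concludes. We can thus assume that $G$ is simple of rank at least two.

One observation will be needed twice. Suppose that $G$ is complex and $-1\in W$. A lift of $-1$ acts by a reflection on each plane $\fp\cap(\fg_\beta+\fg_{-\beta})$. It therefore multiplies the orientation of $X_F$ by
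\begin{equation}\label{eq:sign}
(-1)^{\dim\fa+N_F},\qquad N_F=\#\{\beta>0:\beta|_F=0\}.
\end{equation}

\smallskip\noindent
\emph{The listed algebras of rank two.} For a singular line $F$, the space $Y_F$ is real hyperbolic, so its only invariant form of positive degree is the volume. By~\eqref{eq:ranktwo} we need an element of $G_F$ reversing the orientation of $X_F$. For $\fsl_3(\RR)$ a diagonal matrix of signs does this. For $\fso(2,2\ell+1)$ and $\fg_{2(2)}$, the geodesic symmetry at $o$ is induced by $K$ and $\dim X_F$ is odd. For $\fsp_4(\CC)$ and $\fg_2(\CC)$, use~\eqref{eq:sign}.

\smallskip\noindent
\emph{The algebra $\mathfrak f_{4(4)}$.} The geodesic symmetry is again induced by $K$, so $\sE_{i,j}=0$ unless $i+j$ is even. The Cartan matrix is unimodular, so the products of the $n_\beta^2$ act on the simple root spaces by arbitrary signs. We go through $\sE^+$ according to the type of the root system vanishing on $F_0$.

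The signs exclude any form involving the area of a factor $A_1$; this disposes of the types $A_1$ and $A_1\times A_1$. In types $B_3$ and $C_3$, $i$ is even and $j=1$, so there is no contribution. In type $B_2$ the signs leave only the square of the K\"ahler form, and $j=2$. The four singular lines of the plane $F_0$ are mirrors of the orthogonal system of type $B_2$. So every flag starting with $F_0$ is fixed by a reflection which reverses the area of $F_0$, and again there is no contribution.

There remain the types $A_2$ and $A_2\times A_1$, where $(i,j)=(5,1)$ and the $5$-form is the volume of the $A_2$-factor. Long and short $A_2$ give two summands, which are treated alike. Let $F$ be a plane of type $A_2$. Its stabiliser acts on it as $W'\times\{\pm1\}$, where $W'$ is the Weyl group of the orthogonal system of type $A_2$. The $5$-form is fixed by $W'$ and reversed by $-1$. The singular lines in $F$ are the three mirrors $L$ of $W'$, of type $A_2\times A_1$, and their orthogonals $L'$, of type $B_3$ or $C_3$. The flags $(F,0)$ and $(F,L)$ contribute nothing, whilst each of
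$$(L,0),\quad(F,L'),\quad(F,L,0),\quad(F,L',0)$$
contributes one dimension. The differential maps the first of these onto the third and the second onto the fourth. Thus $\sE^+$ is acyclic.

\smallskip\noindent
\emph{All other algebras.} Since $\sE^+$ vanishes for $k=0$, it suffices to exhibit a non-zero cocycle with $k=1$. For $\mathfrak f_4(\CC)$, take a line $F$ of type $A_2\times A_1$. Its centraliser is connected, so $G_F$ preserves the volume form of $X_F$ by~\eqref{eq:sign}. Place this form on the conjugates of $(F,0)$ and zero on all other flags. This is a cocycle because the volume vanishes on smaller parallel sets.

In the remaining cases we use a finite-dimensional complex representation $\tau$ of $\fg$ and an integer $m\geq2$. For $H\in F$, let $\varphi_F(H)$ be the form on $X_F$ obtained by alternating
$$\tr\big(\tau(H)\tau(U_1)\cdots\tau(U_{2m-1})\big)$$
in the tangent vectors $U_l$. It comes from $Y_F$: after contraction with an element of $F$, a positive even number of the $U_l$ remain, and cyclicity of the trace gives zero. Let $(e_l)$ be an orthonormal basis of $F_0\ominus F_1$ and set
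$$\omega_{(F_0,F_1)}=\sum_l e_l^*\wedge\varphi_{F_0}(e_l).$$
For $H\in F_1\subseteq F_0$, the form $\varphi_{F_1}(H)$ restricts to $\varphi_{F_0}(H)$. Hence the real and imaginary parts of $\omega$ are cocycles in $\sE^+$, and we only need some $\varphi_F(H)$ to be non-zero.

Let $F$ be the hull of $H\in\fp$ and let $\fm$ be a $\theta$-stable semi-simple subalgebra commuting with $H$. On $\fm$, the alternated trace is a non-zero multiple of the primitive form $\chi$ which corresponds under transgression to the invariant polynomial $P(U)=\tr(\tau(H)\tau(U)^m)$. Recall that $\chi=0$ if and only if $P$ is decomposable~\cite[Ch.~VI]{GHV}. If $\chi$ vanishes on $\fm\cap\fp$, then so does its pull-back by the map $g\mapsto g\theta(g)^{-1}$ of the compact dual group. By primitivity, the class of that pull-back is $\chi-\theta^*\chi$. It is therefore enough to arrange that \emph{$P-P\circ\theta$ is indecomposable}. This is achieved as follows.
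\begin{itemize}[leftmargin=2em]
\item Take the standard representation, let $\fm$ be a diagonal block and let $H$ be the identity on that block. In the presence of an invariant form the block is isotropic, $H$ is $-1$ on the dual block and $H$ is $0$ elsewhere. With $m=3$ and $\fm=\fsl_3(\RR)$, this covers $\fsl_d(\RR)$ for $d\geq4$, $\fsp_{2d}(\RR)$ for $d\geq3$, and $\fso(p,q)$ for $p,q\geq3$. With $m=3$ and $\fm=\fsl_2(\HH)$, it covers $\fsl_d(\HH)$ for $d\geq3$, $\fsp(p,q)$ for $p,q\geq2$, and $\fso^*(2d)$ for $d\geq4$. In these cases $P-P\circ\theta$ is a non-zero multiple of $\tr U^3$. With $m=2$ and $\fm=\fsl_2(\CC)$, it covers $\fsl_3(\CC)$ and $\mathfrak{su}(p,q)$ for $p,q\geq2$; here we get a non-zero multiple of $\operatorname{Im}\tr U^2$.

\item For $\fso(2a,2b)$ with $a,b\geq1$ and $a+b\geq3$, take $\fm=\fso(2a-1,2b-1)$, $H\in\fso(1,1)$ and $m=a+b-1$. Let $\tau$ be one half-spin representation plus any number of trivial, vector and adjoint representations. The latter contribute $\theta$-invariant terms. The former splits into the two half-spin representations of $\fm$, which $\theta$ exchanges and on which $H$ has opposite eigenvalues. So $P-P\circ\theta$ is a non-zero multiple of the Pfaffian. This covers $\fso(2,2b)$. By the branching rules $27=16+10+1$, $56=32+12+12$ and $248=128+120$, it also covers
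\begin{gather*}
\fe_{6(2)}\supset\fso(6,4),\quad\fe_{6(-14)}\supset\fso(8,2),\quad\fe_{7(7)}\supset\fso(6,6),\quad\fe_{7(-5)}\supset\fso(8,4),\\
\fe_{7(-25)}\supset\fso(10,2),\quad\fe_{8(8)}\supset\fso(8,8),\quad\fe_{8(-24)}\supset\fso(12,4).
\end{gather*}

\item The algebras $\fe_{6(6)}$ and $\fe_{6(-26)}$ have Levi subalgebras $\fm\oplus\RR H$ with $\fm=\fso(5,5)$ and $\fm=\fso(9,1)$ respectively. In $27=16+10+1$, the element $H$ is non-zero on the half-spin summand. With $m=5$ we obtain the Pfaffian again.
\end{itemize}
Finally, the criterion passes from a real Lie algebra to its complexification. By the classification of simple real Lie algebras, all cases have now been treated.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} M.~Bucher and N.~Monod, \emph{The bounded cohomology of $\SL_2$ over local fields and $S$-integers}, arXiv:1609.05013.

\bibitem{BS} M.~Bucher and A.~Savini, \emph{Continuous cochains on Furstenberg boundaries and injectivity of the comparison map}, arXiv:2510.05333.

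\bibitem{BuM1} M.~Burger and N.~Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. \textbf{1} (1999), 199--235.

\bibitem{BuM2} M.~Burger and N.~Monod, \emph{On and around the bounded cohomology of $\SL_2$}, Rigidity in dynamics and geometry (Cambridge, 2000), Springer, 2002, 19--37.

\bibitem{CCMT} P.-E. Caprace, Y.~Cornulier, N.~Monod and R.~Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. \textbf{17} (2015), 2903--2947.

\bibitem{Dupont} J.~L. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology \textbf{15} (1976), 233--245.

\bibitem{GHV} W.~Greub, S.~Halperin and R.~Vanstone, \emph{Connections, curvature, and cohomology}, vol.~III, Academic Press, 1976.

\bibitem{GCQ} S.~Gu, Y.~Cheng and W.~Qi, \emph{The fourth continuous bounded cohomology of the complex symplectic group}, arXiv:2609.16848.

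\bibitem{HO} T.~Hartnick and A.~Ott, \emph{Bounded cohomology via partial differential equations, I}, Geom. Topol. \textbf{19} (2015), 3603--3643.

\bibitem{KRS1} A.~Kupers, D.~Rudenko and I.~Sierra, \emph{On the surjectivity conjectures of Dupont and Monod}, arXiv:2609.03963.

\bibitem{KRS2} A.~Kupers, D.~Rudenko and I.~Sierra, \emph{On the injectivity conjecture of Monod}, arXiv:2612.22720.

\bibitem{Monod} N.~Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem{MonodICM} N.~Monod, \emph{An invitation to bounded cohomology}, Proc. ICM 2006, vol.~II, Eur. Math. Soc., 1183--1211.

\bibitem{MonodFlat} N.~Monod, \emph{Flatmates and the bounded cohomology of algebraic groups}, arXiv:2407.01709.

\bibitem{PP} P.~Piazza and H.~Posthuma, \emph{Higher genera for proper actions of Lie groups}, arXiv:1801.06676.

\bibitem{Wienhard} A.~Wienhard, \emph{Remarks on and around bounded differential forms}, Pure Appl. Math. Q. \textbf{8} (2012).

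\end{thebibliography}

\end{document}
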